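\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\unit}{\mathbf{1}}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Sharp Constant in the $L^1$ Poincar\'e Inequality]{The Sharp Constant in the $L^1$ Poincar\'e Inequality on the Hamming Cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

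\begin{abstract}
We prove that the best dimension-free constant in the $L^1$ Poincar\'e inequality on the Hamming cube is $C=\sqrt{\pi/2}$, the same as in Gauss space. The inequality is reduced to an extremal problem for randomly ordered walks with a prescribed square function, to which we attach two Bellman functions $\bM$ and $\bL$. An obstacle condition for $\bL$ drives the extremizers to a boundary case, where $\bM$ can be computed exactly. The boundary values also produce a remainder term. They show that the $L^\infty$ norm of $\nabla\Delta^{-1}$ on the $n$-dimensional cube falls short of $\sqrt{\pi/2}$ by a quantity of exact order $n^{-1/2}$.
\end{abstract}

\maketitle

\section{Introduction}

Let the Hamming cube $\{-1,1\}^n$ carry the uniform probability measure, and let $x^j$ be the point $x$ with its $j$-th coordinate flipped. The discrete gradient of a real function $f$ on the cube is
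$$
\nabla f:=(D_1f,\dots,D_nf),\qquad D_jf(x):=\frac{f(x)-f(x^j)}{2},
$$
and $|\cdot|$ stands for the Euclidean norm. Our subject is the smallest constant $C$ for which
\begin{equation}\label{E:Poincare}
\bE|f-\bE f|\le C\,\bE|\nabla f|
\end{equation}
holds for all $n$ and all $f:\{-1,1\}^n\to\bR$. In Gauss space the best constant is $\sqrt{\pi/2}$ (see \cite{Pisier}), so the central limit theorem forces $C\ge\sqrt{\pi/2}$. It has been conjectured that
\begin{equation}\label{E:SharpC}
C=\sqrt{\pi/2}=1.2533\ldots;
\end{equation}
see \cite[Sections 1 and 3.5]{INV}, and also \cite{ILvHV}. We prove this conjecture, in the stronger form
\begin{equation}\label{E:Main}
\bE|f-\bE f|\le\sqrt{\frac{\pi}{2}}\;\bE|\nabla f|-\frac1{14}\,\bE\,\frac{\sum_j|D_jf|^3}{|\nabla f|^2}.
\end{equation}
Here the quotient is read as $0$ where $\nabla f=0$.

\medskip

That $C$ is finite goes back to Talagrand \cite{Talagrand}. Ben Efraim and Lust-Piquard \cite{BELP} obtained $C\le\pi/2=1.5707\ldots$ by noncommutative methods. Ivanisvili, Li, van Handel and Volberg \cite{ILvHV} showed that $C<\pi/2$, and Ivanisvili and Stone \cite{IS} quantified the gain as about $0.00013$. This is the best earlier upper bound known to us. For Boolean $f$ the sharp inequality was proved by Durcik, Ivanisvili, Roos and Xie \cite{DIRX}. The general case does not reduce to the Boolean one, because the coarea formula fails for the Euclidean norm of the discrete gradient.

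Our starting point comes from \cite{ILvHV} and from Ivanisvili, van Handel and Volberg \cite{IvHV}. For $0<p<1$, let $\xi_1,\xi_2,\dots$ be independent, equal to $1$ with probability $p$ and to $0$ otherwise, and write $\bE_p$, $\bP_p$ for their expectation and law. For a finite list $a=(a_1,\dots,a_n)$ of real numbers put
\begin{equation}\label{E:R}
\cR(a):=\frac12\int_0^1\bE_p\Big|\sum_{j}a_j(\xi_j-p)\Big|\,\frac{dp}{p(1-p)}.
\end{equation}
Then $\bE|f-\bE f|\le\bE\,\cR(\nabla f)$. Applying Cauchy--Schwarz for each $p$ gives $\cR(a)\le\frac\pi2|a|$, while a Gaussian in place of the sum would give $\sqrt{\pi/2}\,|a|$. For an individual $p$ the Gaussian bound is false, as $a=(1)$ and $p=1/2$ show. We will prove that it becomes true after integration in $p$.

\medskip

The plan of the proof resembles the treatment by Holmes, Ivanisvili and Volberg \cite{HIV} of Bollobas's problem \cite{Bollobas} on the weak $(1,1)$ constant of the dyadic square function. They attach two mutually dual Bellman functions to one extremal problem and play their obstacle conditions against each other. The sharp constant is then read off from explicit boundary values. We use their notation and terminology for a different extremal problem. Our two functions are dual in the sense of Legendre, whereas theirs are inverse to each other.

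We think of a list with zero sum as the set of steps of a walk that returns to its starting point. Commas denote concatenation of lists, and
$$
S^2(v):=\sum_jv_j^2
$$
is the squared square function of the walk with steps $v$. Let $F$ be a finite, possibly empty, list of positive integers, and let $B$ be its sum. A \emph{completion} of $F$ is a finite list $v$ of non-zero integers with sum $-B$. The steps in $F$ are frozen. They are only needed for the remainder in \eqref{E:Main}, and a reader interested in \eqref{E:SharpC} alone may take $F$ empty.

\begin{definition}\label{D:M}
For $\lambda\in\{B,B+2,B+4,\dots\}$, set
$$
\bM(F,\lambda):=\max\cR(F,v),
$$
the maximum being taken over the completions $v$ of $F$ with $S^2(v)=\lambda$.
\end{definition}

In the second function the square function is no longer fixed, but has a price.

\begin{definition}\label{D:L}
For $\kappa>0$, set
$$
\bL(F,\kappa):=\sup\Big(\cR(F,v)-\frac\kappa2\,S^2(v)\Big),
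$$
the supremum being taken over all completions $v$ of $F$. A completion that attains it is called optimal for $\bL(F,\kappa)$.
\end{definition}

The boundary case is that of completions whose steps cannot be split any further. For an integer $m\ge0$, let $v_m$ consist of $m$ entries $1$ and $m+B$ entries $-1$, and put
$$
\bM_b(F,m):=\cR(F,v_m).
$$

In Section \ref{S:Props} we derive an obstacle condition for $\bL$, by inserting a pair of steps $(1,-1)$, and a main inequality, by splitting a long step. The same quantity, the expected time that the walk spends at $0$, governs both operations. This is the key point of the paper, and it rests on the two rearrangement inequalities of Lemma \ref{L:Green}.

In Section \ref{S:Rel} we deduce first that $\bL$ is determined by $\bM_b$, and then that
$$
\bM(F,B+2m)=\bM_b(F,m).
$$
In words, for a given square function the steps $\pm1$ are extremal. Section \ref{S:Sharp} turns this into \eqref{E:Main} and \eqref{E:SharpC}; see Theorem \ref{T:Main} and Corollary \ref{C:SharpC}. The estimate for $\nabla\Delta^{-1}$ is Corollary \ref{C:Dual}. The formula for $\bM_b$ is proved in Section \ref{S:Bdry}. We do not determine the best constant in \eqref{E:Poincare} for a fixed $n$.

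\section{Properties of the Bellman Functions $\bM$ and $\bL$}\label{S:Props}

\subsection{Basic Properties.}
For a finite list $w$ of integers, with any sum, write $X(w):=\sum_jw_j\xi_j$ and define the \emph{Green function}
\begin{equation}\label{E:G}
G_w(x):=\int_0^1\bP_p\big(X(w)=x\big)\,dp,\qquad x\in\bZ.
\end{equation}

\begin{prop}\label{P:R}
The functional $\cR$ has the following properties.
\begin{enumerate}[\bf1)]
\item It is a seminorm on each $\bR^n$, it does not depend on the order of the entries, and $\cR(a)\le\frac\pi2|a|$. The integrand in \eqref{E:R} is symmetric about $p=1/2$.
\item {\bf Monotonicity:} $\cR(a)\le\cR(a,a')$ for all lists $a,a'$, with equality if $a'$ consists of zeros.
\item {\bf Insertion:} If $a$ is a list of integers with zero sum, then
\begin{equation}\label{E:Insert}
\cR(1,-1,a)-\cR(a)=G_a(0).
\end{equation}
\item {\bf Splitting:} If $(b,w)$ is a list of integers with zero sum and $b\ge2$, then
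\begin{equation}\label{E:Split}
\cR(b,w)-\cR(b-1,1,w)=\sum_{-b<x<0}G_w(x).
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
The bound in {\bf 1)} follows from $\bE_p|\sum a_j(\xi_j-p)|\le|a|\sqrt{p(1-p)}$, and the symmetry from replacing each $\xi_j$ by $1-\xi_j$. The other claims in {\bf 1)} are clear. Property {\bf 2)} is Jensen's inequality, since the added terms are independent of the others and have mean zero.

For a list with zero sum, the centering in \eqref{E:R} disappears and $\sum a_j(\xi_j-p)=X(a)$. Let $\xi,\xi'$ be two further independent copies of $\xi_1$. For $y\in\bZ$ we have
$$
\bE_p|y+\xi-\xi'|-|y|=p(1-p)\big(|y+1|+|y-1|-2|y|\big)=2p(1-p)\unit_{\{y=0\}}
$$
and
\begin{align*}
\bE_p|y+b\xi|-\bE_p|y+(b-1)\xi+\xi'|
&=p(1-p)\big(|y+b|-|y+b-1|-|y+1|+|y|\big)\\
&=2p(1-p)\unit_{\{-b<y<0\}}.
\end{align*}
Put $y=X(a)$ in the first identity and $y=X(w)$ in the second. Taking expectations and integrating against $dp/(2p(1-p))$ gives {\bf 3)} and {\bf 4)}.
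\end{proof}

\subsection{Two Rearrangement Inequalities.}
Let $w$ have $n$ entries. Arrange them in one of the $n!$ possible orders, chosen uniformly at random; equal entries are regarded as distinct objects. Let $W_k$ be the sum of the first $k$ of them, with $W_0=0$. Given that $\xi_1+\dots+\xi_n=k$, the variable $X(w)$ has the law of $W_k$. Since
\begin{equation}\label{E:Beta}
\binom nk\int_0^1p^k(1-p)^{n-k}\,dp=\frac1{n+1},\qquad
\binom nk\int_0^1p^{k+1}(1-p)^{n-k}\,dp=\frac{k+1}{(n+1)(n+2)},
\end{equation}
we see in particular that
\begin{equation}\label{E:Visits}
G_w(x)=\frac1{n+1}\,\bE\,\#\{0\le k\le n:W_k=x\}.
\end{equation}
The next proof permutes and reverses blocks of steps. This is a classical device of fluctuation theory; see \cite[Chapter XII]{Feller}.

\begin{lemma}\label{L:Green}
Let $(b,w)$ be a list of integers with zero sum. Then, for every $x\in\bZ$,
\begin{equation}\label{E:Green}
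G_w(x)\le G_w(0)\le G_{(b,w)}(0).
\end{equation}
\end{lemma}

\begin{proof}
For $r\ge1$, let $A_r(x)$ be the set of orderings of $w$ whose walk $W_0,\dots,W_n$ visits $x$ at least $r$ times. Cut an ordering in $A_r(x)$ at the first and at the $r$-th visit to $x$. This writes it as $\alpha\beta\delta$, where any of the three blocks may be empty. The block $\beta$ has zero sum, and a walk that starts with $\beta$ makes its $r$-th visit to $0$ exactly at the end of $\beta$. Hence $\beta\alpha\delta\in A_r(0)$.

The map $\alpha\beta\delta\mapsto\beta\alpha\delta$ is injective. Indeed, in the new ordering $\beta$ is the initial block that ends at the $r$-th visit to $0$, and $\alpha$ is the shortest block following $\beta$ that has sum $x$. Thus $\#A_r(x)\le\#A_r(0)$. Summing over $r$ and using \eqref{E:Visits} gives the first inequality.

For the second inequality, note that the sum of $w$ is $-b$. Replacing each $\xi_j$ by $1-\xi_j$ therefore gives $\bP_p(X(w)=-b)=\bP_{1-p}(X(w)=0)$, and so
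$$
G_{(b,w)}(0)=\int_0^1\Big((1-p)\,\bP_p(X(w)=0)+p\,\bP_p(X(w)=-b)\Big)dp=\int_0^12(1-p)\,\bP_p(X(w)=0)\,dp.
$$
Let $Z:=\{0\le k\le n:W_k=0\}$. By \eqref{E:Beta},
\begin{equation}\label{E:Diff}
G_{(b,w)}(0)-G_w(0)=\int_0^1(1-2p)\,\bP_p(X(w)=0)\,dp=\frac1{(n+1)(n+2)}\,\bE\sum_{k\in Z}(n-2k).
\end{equation}
Put $\gamma:=\max Z$, and reverse the order of the first $\gamma$ steps. This replaces $W_k$ by $-W_{\gamma-k}$ for $k\le\gamma$ and leaves the later values unchanged. It is therefore an involution of the set of orderings which preserves $\gamma$ and sends $Z$ to $\gamma-Z$. Consequently $\bE\sum_{k\in Z}(\gamma-2k)=0$. As $\gamma\le n$, the right side of \eqref{E:Diff} is non-negative.
\end{proof}

\subsection{The Obstacle Condition and the Main Inequality.}

\begin{prop}\label{P:ML}
Let $F$ be a list of positive integers with sum $B$, and let $\kappa>0$.
\begin{enumerate}[\bf1)]
\item {\bf Domain:} As $v$ runs over the completions of $F$, the values of $S^2(v)$ are exactly $B,B+2,B+4,\dots$. The extrema defining $\bM$ and $\bL$ are attained.
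\item {\bf Obstacle Condition:} If $v$ is optimal for $\bL(F,\kappa)$, then
\begin{equation}\label{E:OC}
G_{(F,v)}(0)\le\kappa.
\end{equation}
\item {\bf Main Inequality:} Let $v$ be a completion with an entry $b$ such that $|b|\ge2$. Let $v'$ be obtained by replacing this entry with the two entries $b-\sgn b$ and $\sgn b$. Then $v'$ is a completion, $S^2(v')<S^2(v)$, and
\begin{equation}\label{E:MI}
\cR(F,v)-\cR(F,v')\le\tfrac12\,G_{(F,v)}(0)\,\big(S^2(v)-S^2(v')\big).
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
For a completion $v$ we have $S^2(v)\ge\sum|v_j|\ge B$ and $S^2(v)\equiv\sum v_j\equiv B\pmod 2$. Also $S^2(v_m)=B+2m$. Only finitely many completions satisfy a given bound on $S^2(v)$. By Proposition \ref{P:R},
$$
\cR(F,v)-\frac\kappa2S^2(v)\le\frac\pi2\sqrt{S^2(F)+S^2(v)}-\frac\kappa2S^2(v),
$$
and the right side tends to $-\infty$ as $S^2(v)\to\infty$. This proves {\bf 1)}.

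Inserting the pair $(1,-1)$ into $v$ raises $S^2(v)$ by $2$. By \eqref{E:Insert}, it changes the quantity maximized in Definition \ref{D:L} by $G_{(F,v)}(0)-\kappa$. This change cannot be positive if $v$ is optimal, which is {\bf 2)}.

For {\bf 3)}, write $(F,v)=(b,w)$ up to order, and observe that $S^2(v)-S^2(v')=2(|b|-1)$. If $b\ge2$, then \eqref{E:Split} and \eqref{E:Green} give
$$
\cR(F,v)-\cR(F,v')=\sum_{-b<x<0}G_w(x)\le(b-1)\,G_{(b,w)}(0).
$$
If $b\le-2$, apply the same estimate to the list $(-b,-w)$. Changing all signs affects neither $\cR$ nor the value of the Green function at $0$.
\end{proof}

\section{Relationships between $\bM$ and $\bL$}\label{S:Rel}

\begin{theorem}\label{T:Rel}
The function $\bL$ is determined by $\bM$, and in fact by the boundary values $\bM_b$:
\begin{equation}\label{E:Rel}
\bL(F,\kappa)=\max_{\lambda}\Big(\bM(F,\lambda)-\frac\kappa2\lambda\Big)=\max_{m\ge0}\Big(\bM_b(F,m)-\frac\kappa2(B+2m)\Big).
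\end{equation}
\end{theorem}

\begin{proof}
The first equality follows by sorting the completions according to $S^2(v)$. For the second, choose among the optimal completions one with the smallest $S^2(v)$. Suppose that it has an entry $b$ with $|b|\ge2$. The main inequality \eqref{E:MI} and the obstacle condition \eqref{E:OC} then give
$$
\cR(F,v')-\frac\kappa2S^2(v')\ge\cR(F,v)-\frac\kappa2S^2(v).
$$
So $v'$ is optimal too, although $S^2(v')<S^2(v)$. This contradiction shows that all entries of $v$ are $\pm1$. Up to order, $v$ is then one of the lists $v_m$.
\end{proof}

\subsection{The Optimal Obstacle Condition.}
To pass back from $\bL$ to $\bM$ we need the boundary values. The following formula is proved in Section \ref{S:Bdry}.

\begin{theorem}\label{T:Bdry}
If $a$ is a list of non-zero integers with zero sum, and $a_j\ge-1$ for all $j$, then
\begin{equation}\label{E:Formula}
\cR(a)=\int_0^1\Big(1-\prod_j(1+a_js)\Big)\frac{ds}{s^2}.
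\end{equation}
In particular,
\begin{equation}\label{E:Mb}
\bM_b(F,m)=\int_0^1\Big(1-(1-s^2)^m(1-s)^B\prod_{b\in F}(1+bs)\Big)\frac{ds}{s^2}.
\end{equation}
\end{theorem}

By \eqref{E:Mb}, the increments
\begin{equation}\label{E:kappa}
\kappa_m:=\bM_b(F,m+1)-\bM_b(F,m)=\int_0^1(1-s^2)^m(1-s)^B\prod_{b\in F}(1+bs)\,ds
\end{equation}
are positive and decrease with $m$. Hence $\bM_b(F,\cdot)$ is a concave sequence. In view of \eqref{E:Rel}, the completion $v_m$ is optimal for $\bL(F,\kappa)$ exactly when $\kappa_m\le\kappa\le\kappa_{m-1}$, where $\kappa_{-1}:=\infty$. Thus the boundary values of $\bM$ locate the obstacle for $\bL$. This in turn determines $\bM$ everywhere.

\begin{theorem}\label{T:M}
For every $F$ and every integer $m\ge0$ we have $\bM(F,B+2m)=\bM_b(F,m)$.
\end{theorem}

\begin{proof}
Since $v_m$ is a completion with $S^2(v_m)=B+2m$, we have $\bM(F,B+2m)\ge\bM_b(F,m)$. For the converse take $\kappa=\kappa_m$, so that $v_m$ is optimal. Then
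$$
\bM(F,B+2m)\le\bL(F,\kappa_m)+\frac{\kappa_m}2(B+2m)=\bM_b(F,m).\qedhere
$$
\end{proof}

\section{The Sharp Inequality on the Hamming Cube}\label{S:Sharp}

We first pass from integer steps to real ones. For $a\in\bR^n$ and $t\ge0$ let
$$
P_a(t):=\prod_{a_j>0}(1+a_jt)e^{-a_jt}\prod_{a_j<0}e^{-a_j^2t^2/2}.
$$
Since $e^{-y^2/2}\le(1+y)e^{-y}\le1$ for $y\ge0$, we have
\begin{equation}\label{E:Pa}
e^{-|a|^2t^2/2}\le P_a(t)\le1.
\end{equation}

\begin{theorem}\label{T:R}
For every non-zero $a\in\bR^n$,
\begin{equation}\label{E:R-int}
\cR(a)\le\int_0^\infty\big(1-P_a(t)\big)\frac{dt}{t^2},
\end{equation}
and consequently
\begin{equation}\label{E:R-bound}
\cR(a)\le\sqrt{\frac\pi2}\,|a|-\frac{\sum_j|a_j|^3}{14\,|a|^2}\le\Big(\sqrt{\frac\pi2}-\frac1{14\sqrt n}\Big)|a|.
\end{equation}
\end{theorem}

\begin{proof}
Suppose first that $a$ has integer entries and zero sum. Put $A:=\sum_{a_j>0}a_j$ and $\sigma^2:=\sum_{a_j<0}a_j^2$. For an integer $N\ge2$, let $F$ consist of the positive entries of $Na$ and let $v$ consist of its negative entries. Then $v$ is a completion of $F$, with $B=NA$ and $S^2(v)=N^2\sigma^2=B+2m$ for some integer $m\ge0$. Theorem \ref{T:M} gives $N\cR(a)=\cR(F,v)\le\bM_b(F,m)$. After the substitution $s=t/N$ in \eqref{E:Mb}, this reads
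$$
\cR(a)\le\int_0^N\big(1-Q_N(t)\big)\frac{dt}{t^2},\qquad
Q_N(t):=\Big(1-\frac{t^2}{N^2}\Big)^{m}\Big(1-\frac tN\Big)^{NA}\prod_{a_j>0}(1+a_jt).
$$
As $N\to\infty$ we have $m/N^2\to\sigma^2/2$, so $Q_N(t)\to P_a(t)$ for each $t$.

To pass to the limit, note that $Q_N(t)$ is the product of the numbers $1+ct/N$, where $c$ runs over the list $(F,v_m)$. These $c$ are at least $-1$, their sum is $0$, and the sum of their squares is $N^2|a|^2$. From $1+y\le e^y$ we get $0\le Q_N\le1$ on $[0,N]$. From $\log(1+y)\ge y-y^2$, valid for $y\ge-1/2$, we get $Q_N(t)\ge e^{-|a|^2t^2}$ for $t\le1$. So the integrand is dominated by $|a|^2$ on $[0,1]$ and by $t^{-2}$ on $[1,\infty)$, and \eqref{E:R-int} follows for such $a$.

Both sides of \eqref{E:R-int} are positively homogeneous of degree one in $a$. Both are continuous in $a$, the right side by \eqref{E:Pa} and dominated convergence. Hence \eqref{E:R-int} holds for all real $a$ with zero sum.

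If $a$ has sum $u\ne0$, let $a^{(N)}$ be $a$ followed by $N$ entries equal to $-u/N$. This list has zero sum. Moreover $\cR(a)\le\cR(a^{(N)})$ by monotonicity, and $P_{a^{(N)}}(t)\ge P_a(t)e^{-u^2t^2/(2N)}$ by \eqref{E:Pa}. Therefore
$$
\cR(a)\le\int_0^\infty\Big(1-P_a(t)e^{-u^2t^2/(2N)}\Big)\frac{dt}{t^2},
$$
and letting $N\to\infty$ completes the proof of \eqref{E:R-int}.

For \eqref{E:R-bound} we may assume $|a|=1$. If $y\ge0$, then
$$
h(y):=\log(1+y)-y+\frac{y^2}2=\int_0^y\frac{z^2}{1+z}\,dz\ge\frac{y^3}{3(1+y)}.
$$
Put $\beta_+:=\sum_{a_j>0}a_j^3$. Since $a_j\le1$ for all $j$,
$$
P_a(t)=e^{-t^2/2}\exp\Big(\sum_{a_j>0}h(a_jt)\Big)\ge e^{-t^2/2}\Big(1+\frac{\beta_+t^3}{3(1+t)}\Big).
$$
Integration by parts gives $\int_0^\infty(1-e^{-t^2/2})\,t^{-2}\,dt=\sqrt{\pi/2}$. Also, $te^{-t^2/2}\,dt$ is a probability measure on $(0,\infty)$ with mean $\sqrt{\pi/2}$. So \eqref{E:R-int} and Jensen's inequality yield
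$$
\cR(a)\le\sqrt{\frac\pi2}-\frac{\beta_+}3\int_0^\infty\frac{te^{-t^2/2}}{1+t}\,dt
\le\sqrt{\frac\pi2}-\frac{\beta_+}{3(1+\sqrt{\pi/2})}\le\sqrt{\frac\pi2}-\frac{\beta_+}7.
$$
Averaging this with the same bound for $\cR(-a)=\cR(a)$ gives the first inequality in \eqref{E:R-bound}. The second is H\"older's inequality $\sum|a_j|^3\ge n^{-1/2}|a|^3$.
\end{proof}

We now return to the cube. The Walsh functions $\chi_T(x)=\prod_{j\in T}x_j$ satisfy $D_j\chi_T=\unit_{\{j\in T\}}\chi_T$. So each $D_j$ is an orthogonal projection, and $\Delta:=\sum_jD_j$ multiplies $\chi_T$ by $\#T$. Let $\Delta^{-1}$ be the inverse of $\Delta$ on functions of mean zero, extended by $0$ on constants. Let $x^\xi$ be the point with coordinates $x_j(1-2\xi_j)$. The identity below is the integrated form of the heat kernel formula used in \cite{ILvHV,IvHV}; we include the short verification.

\begin{prop}\label{P:Kernel}
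For $g:\{-1,1\}^n\to\bR$, $x\in\{-1,1\}^n$ and $a\in\bR^n$,
\begin{equation}\label{E:Kernel}
a\cdot\nabla\Delta^{-1}g(x)=-\int_0^{1/2}\bE_p\Big[g(x^\xi)\sum_ja_j(\xi_j-p)\Big]\frac{dp}{p(1-p)}.
\end{equation}
In particular, $|a\cdot\nabla\Delta^{-1}g(x)|\le\cR(a)\,\|g\|_\infty$.
\end{prop}

\begin{proof}
By linearity it is enough to take $g=\chi_T$ and to let $a$ be the $j$-th basis vector. If $j\notin T$, both sides vanish. If $j\in T$, then
$$
\bE_p\big[\chi_T(x^\xi)(\xi_j-p)\big]=-2p(1-p)(1-2p)^{\#T-1}\chi_T(x),
$$
so the right side of \eqref{E:Kernel} equals $\chi_T(x)/\#T$, as does the left side. The last claim follows from the symmetry of the integrand in \eqref{E:R}.
\end{proof}

\begin{theorem}\label{T:Main}
Every $f:\{-1,1\}^n\to\bR$ satisfies \eqref{E:Main}. In particular,
$$
\bE|f-\bE f|\le\Big(\sqrt{\frac\pi2}-\frac1{14\sqrt n}\Big)\,\bE|\nabla f|.
$$
\end{theorem}

\begin{proof}
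Let $g:=\sgn(f-\bE f)$. Since the $D_j$ are orthogonal projections,
$$
\bE|f-\bE f|=\bE\big[f\,(g-\bE g)\big]=\sum_j\bE\big[f\,D_j\Delta^{-1}g\big]=\bE\big[\nabla f\cdot\nabla\Delta^{-1}g\big].
$$
By Proposition \ref{P:Kernel}, applied at each point $x$ with $a=\nabla f(x)$, this is at most $\bE\,\cR(\nabla f)$. Now use \eqref{E:R-bound}.
\end{proof}

\begin{corollary}\label{C:SharpC}
The sharp dimension-free constant in \eqref{E:Poincare} is $C=\sqrt{\pi/2}$. The same constant is sharp in the weak $(1,1)$ inequality
$$
\bP\big(|f-\bE f|\ge\lambda\big)\le\frac C\lambda\,\bE|\nabla f|,\qquad\lambda>0.
$$
\end{corollary}

\begin{proof}
Both upper bounds follow from Theorem \ref{T:Main} and Chebyshev's inequality. It remains to bound the weak-type constant from below, which is done by the usual Gaussian example. Fix $\varepsilon>0$, and put
$$
\psi(z):=\tanh(z/\varepsilon),\qquad Z_n:=n^{-1/2}\sum_jx_j,\qquad f_n:=\psi(Z_n).
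$$
Then $\bE f_n=0$. By Taylor's formula $D_jf_n=n^{-1/2}x_j\psi'(Z_n)+O(1/n)$ uniformly in $x$ and $j$, so $|\nabla f_n|=\psi'(Z_n)+O(n^{-1/2})$. If $Z$ is a standard Gaussian, the central limit theorem gives
$$
\bE|\nabla f_n|\to\bE\psi'(Z)\le\frac1{\sqrt{2\pi}}\int_\bR\psi'=\sqrt{\frac2\pi},\qquad
\bP(|f_n|\ge\lambda)\to\bP(|\psi(Z)|\ge\lambda).
$$
For $\lambda<1$, the last probability tends to $1$ as $\varepsilon\to0$. Letting $\lambda\to1$ gives $C\ge\sqrt{\pi/2}$.
\end{proof}

The next corollary concerns the dual quantity studied in \cite{ILvHV}. It also shows that the order of the remainder in \eqref{E:R-bound} cannot be improved.

\begin{corollary}\label{C:Dual}
Let $K_n$ be the supremum of $|\nabla\Delta^{-1}g(x)|$ over $x\in\{-1,1\}^n$ and real $g$ with $\|g\|_\infty\le1$. For $n\ge2$,
$$
\sqrt{\frac\pi2}-\frac1{\sqrt{n-1}}\le K_n\le\sqrt{\frac\pi2}-\frac1{14\sqrt n}.
$$
\end{corollary}

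\begin{proof}
For the upper bound, take $a=\nabla\Delta^{-1}g(x)$ in Proposition \ref{P:Kernel} and use \eqref{E:R-bound}.

For the lower bound, let $m=\lfloor n/2\rfloor$. Let $a\in\bR^n$ have $m$ entries $1$ and $m$ entries $-1$, and one entry $0$ if $n$ is odd. Fix $x$ and define $g$ by $g(x^\xi):=-\sgn\sum_ja_j\xi_j$. Since $a$ has zero sum, \eqref{E:Kernel} and \eqref{E:Formula} give
$$
a\cdot\nabla\Delta^{-1}g(x)=\cR(a)=\int_0^1\frac{1-(1-s^2)^m}{s^2}\,ds\ge\int_0^\infty\frac{1-e^{-ms^2}}{s^2}\,ds-1=\sqrt{\pi m}-1.
$$
Divide by $|a|=\sqrt{2m}$, and note that $2m\ge n-1$.
\end{proof}

\begin{remark}
The functional $\cR$ has a probabilistic meaning, which the proofs do not use. If $a$ has zero sum and $W_k$ are its randomly ordered partial sums, then
$$
\cR(a)=\int_0^1\bE_p\Big|\sum_ja_j\xi_j\Big|\,\frac{dp}p=\sum_{k=1}^n\frac{\bE|W_k|}k.
$$
Kac's formula \cite{Kac} states that $\bE\max_{0\le k\le n}W_k=\sum_{k=1}^n\bE\max(W_k,0)/k$. So $\cR(a)$ is the expected range of the walk. Theorem \ref{T:R} says that this never exceeds the expected range of the Brownian bridge with the same quadratic variation.
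\end{remark}

\section{Proof of the Boundary Values $\bM_b$}\label{S:Bdry}

It remains to prove Theorem \ref{T:Bdry}. We begin with the Green function of a walk that can only descend by unit steps. The lemma belongs to the circle of ballot theorems (see \cite{Takacs}), and we give a direct proof.

\begin{lemma}\label{L:Ballot}
Let $w$ be a list of integers $w_j\ge-1$ with sum $-b\le0$. Then
$$
G_w(x)=\int_0^1\prod_j(1+w_js)\,ds\qquad\text{for all integers } x \text{ with } -b\le x\le0.
$$
\end{lemma}

\begin{proof}
By \eqref{E:G}, the numbers $G_w(x)$ are the coefficients of the Laurent polynomial
$$
\Gamma(z):=\sum_xG_w(x)z^x=\int_0^1\prod_j\big(1+p(z^{w_j}-1)\big)\,dp.
$$
Put $q_j(z):=(z^{w_j}-1)/(1-z^{-1})$. This is the constant $-1$ if $w_j=-1$, the constant $0$ if $w_j=0$, and $z+z^2+\dots+z^{w_j}$ if $w_j\ge1$. In all cases $q_j$ is a polynomial and $q_j(1)=w_j$. For real $z>1$, the substitution $s=p(1-z^{-1})$ gives
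$$
\Gamma(z)=\frac1{1-z^{-1}}\int_0^{1-1/z}\prod_j\big(1+sq_j(z)\big)\,ds.
$$
We compare the last integral with the polynomial $Q(z):=\int_0^1\prod_j(1+sq_j(z))\,ds$.

Let $N$ be the number of entries equal to $-1$, so that the other entries have sum $N-b$. For $1-1/z\le s\le1$, the factors with $w_j=-1$ contribute $(1-s)^N\le z^{-N}$. The remaining factors contribute $O(z^{N-b})$ as $z\to+\infty$. This interval has length $1/z$, and so
$$
\Gamma(z)=Q(z)\,(1+z^{-1}+z^{-2}+\cdots)+O(z^{-b-1}),\qquad z\to+\infty.
$$
Hence, for $x\ge-b$, the number $G_w(x)$ is the coefficient of $z^x$ in $Q(z)(1+z^{-1}+\cdots)$. If also $x\le0$, this coefficient is the sum of all coefficients of $Q$, that is, $Q(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Bdry}]
Denote the right side of \eqref{E:Formula} by $J(a)$. It is finite, because $a$ has zero sum and so the product has no linear term. We check that $J$ and $\cR$ change in the same way under insertion and splitting. All lists below have entries at least $-1$.

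If $a$ has zero sum, then Lemma \ref{L:Ballot} and \eqref{E:Insert} give
$$
J(1,-1,a)-J(a)=\int_0^1\prod_j(1+a_js)\,ds=G_a(0)=\cR(1,-1,a)-\cR(a).
$$
Next, let $(b,w)$ have zero sum, with $b\ge2$. Since $(1+(b-1)s)(1+s)-(1+bs)=(b-1)s^2$, Lemma \ref{L:Ballot} and \eqref{E:Split} give
$$
J(b,w)-J(b-1,1,w)=(b-1)\int_0^1\prod_j(1+w_js)\,ds=\sum_{-b<x<0}G_w(x)=\cR(b,w)-\cR(b-1,1,w).
$$

Repeated splitting turns any list as in the theorem into one with entries $\pm1$ only. Removing the pairs $(1,-1)$ then leaves the empty list, on which $J$ and $\cR$ both vanish. This proves \eqref{E:Formula}, and \eqref{E:Mb} is the case $a=(F,v_m)$.
\end{proof}

\end{document}
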